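\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\kb}{\overline{k}}
\newcommand{\mc}{\mathcal}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}

\title[The standard conjectures and integral $1$-cycles]
{The standard conjectures and integral $1$-cycles\\ over finite fields}
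\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d$ over a finite field of odd characteristic $p$, and let $\ell\neq p$ be any prime. We prove that Grothendieck's standard conjecture of Lefschetz type implies that the cycle map
\[CH^{d-1}(X)_{\Z_\ell}\longrightarrow H^{2d-2}(X,\Z_\ell(d-1))\]
has torsion-free cokernel. If $X$ lifts to the Witt vectors, the same conclusion follows from the rational Hodge conjecture over $\C$. No form of the Tate conjecture is assumed.

Under these hypotheses, degree $3$ unramified cohomology of threefolds is divisible, and Colliot-Th\'el\`ene's local--global conjecture for zero-cycles over global function fields holds for every variety having a smooth projective model with finite Brauer group. The required divisors are constructed from the graph of Frobenius and the determinant of the vanishing cohomology of a surface.
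\end{abstract}

\maketitle

\section{Introduction}

On a complex projective variety, a class of homological degree $2$ may fail to be algebraic although one of its multiples is. Over a finite field no such class is known, and Colliot-Th\'el\`ene and Kahn ask whether the group which would detect it on a threefold can ever be non-zero \cite[Question~5.4]{CTK}. The general results on this problem \cite{Sch98,Sch99,SS} assume at least the Tate conjecture for divisors on all surfaces, that is, the Birch and Swinnerton-Dyer conjecture over function fields. We show that this arithmetic hypothesis can be replaced by a purely geometric one, and we reach every prime $\ell\neq p$.

\subsection{Integral $1$-cycles without the Tate conjecture}
For a smooth projective variety $X$ of dimension $d$ over a finite field $k$, consider the cycle map
\begin{equation}\label{eq:cl}
CH^{d-1}(X)_{\Z_\ell}\longrightarrow H^{2d-2}(X,\Z_\ell(d-1)).
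\end{equation}
The strong integral Tate conjecture for $1$-cycles predicts that it is surjective.

\begin{thm}\label{thm:main}
Let $k$ be a finite field of characteristic $p>2$, and let $\ell\neq p$ be a prime. Assume the Lefschetz standard conjecture for the $\ell$-adic cohomology of smooth projective varieties over $\kb$. Then, for every smooth projective $k$-variety $X$ of dimension $d\geq1$, the cokernel of \eqref{eq:cl} is torsion-free. In particular:
\begin{enumerate}
\item[(i)] the $\ell$-adic Abel--Jacobi map from homologically trivial $1$-cycles on $X$ to $H^1(k,H^{2d-3}(X_{\kb},\Z_\ell(d-1)))$ is surjective;
\item[(ii)] the map \eqref{eq:cl} is surjective if and only if $X$ itself satisfies the Tate conjecture for divisors;
\item[(iii)] if $d=3$, the group $H^3_{\mathrm{nr}}(k(X)/k,\Q_\ell/\Z_\ell(2))$ is divisible.
\end{enumerate}
\end{thm}

For liftable varieties, a hypothesis about complex varieties is enough.

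\begin{thm}\label{thm:hodge}
Assume the rational Hodge conjecture for smooth projective complex varieties. Let $k$ be a finite field of characteristic $p>2$, and let $X$ be a $k$-variety with a smooth projective lifting to $W(k)$. Then all the conclusions of Theorem~\ref{thm:main} hold for $X$ and every prime $\ell\neq p$.
\end{thm}

\begin{cor}\label{cor:kollar}
The rational Hodge conjecture implies that every smooth complete intersection of dimension at least $3$ in a projective space over a finite field of characteristic $p>2$ carries a $1$-cycle whose degree is a power of $p$.
\end{cor}

We comment on these statements and on earlier work.

\begin{enumerate}
\item Assuming the Tate conjecture for surfaces, Schoen \cite{Sch98} proved the integral Tate conjecture for $1$-cycles over $\kb$. Over $k$ itself, the closest results are those of Scavia and Suzuki, who build on \cite{Sch99}. They prove that \eqref{eq:cl} is surjective for all but finitely many $\ell$: for liftable $X$ under the Tate conjecture for surfaces \cite[Theorem~1.2]{SS}, and for all $X$ under the full Tate conjecture with semisimplicity \cite[Theorem~4.7]{SS}. The latter hypothesis implies the Lefschetz standard conjecture, so Theorem~\ref{thm:main} shows in particular that there are no exceptional primes. Such primes matter: in Corollary~\ref{cor:kollar}, only the divisors of the degree are at issue.

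\item The cycle map is known to be surjective unconditionally for some classes of varieties. These include the cube of the Fermat cubic, apart from a few small primes \cite[Theorem~1.1]{SS}, and fibrations over a curve with separably rationally connected fibers, by Tian and Xu \cite[Theorem~1.3]{TX}.

\item Koll\'ar \cite{Kol} showed that very general complex hypersurfaces in $\P^4$ of suitable degrees carry no $1$-cycle of degree $1$, and there are such examples over number fields \cite{Tot}. By Corollary~\ref{cor:kollar}, an example of degree prime to $p$ over a finite field of odd characteristic $p$ would disprove the Hodge conjecture. So would a liftable threefold whose group $H^3_{\mathrm{nr}}$ is finite and non-zero.

\item The group in (iii) is finite when $X$ is an abelian threefold or a product of three curves \cite[Th\'eor\`eme~3.18]{CTK}, and then (iii) says that it vanishes.

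\item Both theorems are conditional, and they do not settle \cite[Question~5.4]{CTK} in full. We do not treat $\ell=p$ or $p=2$, and for a general threefold we do not exclude a non-zero divisible group in (iii).
\end{enumerate}

\subsection{Zero-cycles over global function fields}
Let $C$ be a smooth projective curve over $k$ with function field $K$. Let $X\to C$ be a dominant morphism from a smooth projective $k$-variety, with smooth and geometrically integral generic fiber $X_K$ of dimension $n$. The following is \cite[Conjecture~2.2]{CT}.

\begin{conj}[Colliot-Th\'el\`ene]\label{conj:CT}
Let $\ell\neq p$, and let $(z_v)_v\in\prod_vCH_0(X_{K_v})$ satisfy $\sum_v\inv_vA(z_v)=0$ for all $A\in\Br(X_K)\{\ell\}$. Then for each $m\geq1$ there is a zero-cycle on $X_K$ which has the same class as $z_v$ in $H^{2n}(X_{K_v},\mu_{\ell^m}^{\otimes n})$ for every place $v$ of $K$.
\end{conj}

\begin{cor}\label{cor:CT}
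Suppose that $p>2$. Assume either the Lefschetz standard conjecture over $\kb$, or the Hodge conjecture and that $X$ has a smooth projective lifting to $W(k)$.
\begin{enumerate}
\item[(i)] If $\Br(X)\{\ell\}$ is finite, then Conjecture~\ref{conj:CT} holds for $X_K$ and $\ell$.
\item[(ii)] If $X_K$ is a complete intersection of dimension at least $3$ in a projective space, then Conjecture~\ref{conj:CT} holds for all $\ell\neq p$. If moreover every $X_{K_v}$ has a zero-cycle of degree $1$, then $X_K$ has a zero-cycle whose degree is a power of $p$.
\end{enumerate}
\end{cor}

For example, the Hodge conjecture implies the Hasse principle for zero-cycles of degree $1$ on every smooth hypersurface in $\P^N_{k(t)}$, $N\geq4$, which has degree prime to $p$ and smooth closure in $\P^N\times\P^1$.

\subsection{Constructing divisors from Frobenius}
As in \cite{Sch99,SS}, the source of Tate classes is the fact that a rotation of an odd-dimensional quadratic space fixes a vector. We apply this to the Frobenius $F$ acting on the vanishing cohomology $V$ of a surface $S$ in a threefold $X$, where $\dim V=2m+1$. The proof has two parts.

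The first part is unconditional. We show that every class in $H^4(X,\Z_\ell(2))$ comes from a surface on which the forced fixed line is the whole kernel of $F-F^{-1}$ on $V$ (Theorem~\ref{thm:surface}). Instead of studying a connecting map modulo $\ell$, we let the integral monodromy act on an affine space over the module of Lefschetz thimbles. We find an element with a fixed point by means of Eichler transvections, in the manner of Ebeling \cite{Eb84} and Beauville \cite{Bea}.

The second part shows that this line is algebraic. The graph of Frobenius makes the bivector $\omega=F-F^{-1}\in\bigwedge^2V$ algebraic, and the line is spanned by the contraction of $\omega^m$ with the determinant of $V$. Over $\C$ the determinant is a Hodge class on $S^{2m+1}$, a well-known test case for the Hodge conjecture \cite{Voi}. In characteristic $p$, it is a Pfaffian of Frobenius for suitable surfaces with $\dim V$ even. The Lefschetz standard conjecture moves this cycle in a pencil, and acquiring a node makes $\dim V$ odd. Finally, a class on a surface which is rationally a divisor class is integrally one. This is why a rational hypothesis gives an integral conclusion.

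\subsection{Organization of the paper}
Section~\ref{sec:groups} contains the group theory, and Section~\ref{sec:thimbles} applies it to hypersurface sections of a threefold. Section~\ref{sec:det} treats determinants. The results stated above are proved in Section~\ref{sec:proofs}.

\subsection*{Notation}
Throughout, $k$ is a finite field of characteristic $p>2$ and $\ell\neq p$ is a prime. Varieties are geometrically integral. Over an algebraically closed field, a class in $H^{2i}(Y,\Q_\ell(i))$ is \emph{algebraic} if it is a $\Q_\ell$-linear combination of cycle classes. A linear map is algebraic if it is induced by an algebraic class on a product.

If $Y$ is smooth and projective, cup product with an ample class $\eta$ is part of an $\mathfrak{sl}_2$-triple on $H^*(Y,\Q_\ell)$ by hard Lefschetz \cite[4.1.1]{Del}. We write $\eta^\vee$ for the member of degree $-2$. The \emph{Lefschetz standard conjecture} for $Y$ says that $\eta^\vee$ is algebraic. It does not depend on $\eta$, and it implies that the inverses of the hard Lefschetz isomorphisms are algebraic \cite[\S2]{Kle}.

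If $i\colon S\hookrightarrow X$ is a smooth ample divisor in a smooth projective threefold, $V(S)$ denotes the kernel of $i_*$ on the geometric cohomology group $H^2(\overline S,\Q_\ell(1))$. By hard Lefschetz there is an orthogonal decomposition
\begin{equation}\label{eq:orth}
H^2(\overline S,\Q_\ell(1))=i^*H^2(\overline X,\Q_\ell(1))\oplus V(S),
\end{equation}
and the projector onto $V(S)$ is $1-i^*\circ[S]^{-1}\circ i_*$.

\section{Reflection groups over $\Z_\ell$}\label{sec:groups}

Let $M$ be a finitely generated $\Z_\ell$-module with a symmetric bilinear form $M\times M\to\Z_\ell$. The module may have torsion, and the form may be degenerate. Let $\Delta\subset M$ be a set of vectors of square $-2$, and let $\Lambda$ be its span. For $\delta\in\Delta$ put $r_\delta(x)=x+\pair x\delta\delta$, and let $R\subset\operatorname{Aut}(M)$ be the closed subgroup generated by the $r_\delta$. For $u\in\Lambda$ we have $q(u):=\pair uu/2\in\Z_\ell$.

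Let $E_8$ be the negative definite root lattice, with highest root $\theta$. Let $E_{10}$ be the orthogonal sum of $E_8$ and a hyperbolic plane with isotropic basis $f,f'$, where $\pair f{f'}=1$. The \emph{simple roots} of $E_{10}$ are those of $E_8$ together with $f-\theta$ and $f'-f$. They form a basis.

\begin{ass}\label{ass:lattice}
\leavevmode
\begin{enumerate}
\item The set $\Delta$ is a single $R$-orbit.
\item It contains ten vectors with the Gram matrix of the simple roots of $E_{10}$.
\item The radical of $\Lambda$ is orthogonal to $M$.
\end{enumerate}
\end{ass}

We make these assumptions for the whole section. By (2), $\Lambda$ contains a unimodular submodule $E=\Pi\oplus E_0$, where $\Pi=\Z_\ell f\oplus\Z_\ell f'$ and $E_0=E_8\otimes\Z_\ell$. The module $E_0$ is a sum of hyperbolic planes, so $q$ takes every value in $\Z_\ell$ on its primitive vectors.

Write $M=\Pi\oplus M_0$ and $\Lambda=\Pi\oplus\Lambda_0$ (orthogonal sums), and denote $af'+bf+x_0$ by $(a,b,x_0)$. For $u\in\Lambda_0$, the \emph{Eichler transvection}
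\[
t_u(a,b,x_0)=\bigl(a,\ b-\pair{x_0}u-a\,q(u),\ x_0+au\bigr)
\]
is an isometry, and $t_ut_{u'}=t_{u+u'}$. The reflection $\iota=r_{f'-f}\in R$ exchanges $f$ and $f'$; put $t'_u=\iota t_u\iota$. A direct computation gives
\begin{equation}\label{eq:transv}
t_\delta=r_{\delta+f}\,r_\delta\qquad\text{for }\delta\in\Lambda_0\text{ with }\pair\delta\delta=-2.
\end{equation}

The next lemma is an $\ell$-adic version of Eichler's criterion and of Ebeling's theorem on vanishing lattices; compare \cite[\S3]{GHS} and \cite{Eb84}.

\begin{lem}\label{lem:eichler}
The group $R$ contains $t_u$ and $t'_u$ for all $u\in\Lambda_0$. If $x,y\in M$ satisfy
\[
x-y\in\Lambda,\qquad \pair xx=\pair yy,\qquad \pair x\Lambda=\pair y\Lambda=\Z_\ell,
\]
then $y\in Rx$.
\end{lem}

\begin{proof}
Let $N=\{u\in\Lambda_0:t_u\in R\}$. It is a submodule, because $R$ is closed, and $t'_u\in R$ for $u\in N$. The Weyl group of $E_8$ fixes $f$ and is transitive on roots. Hence $\rho$ and $\rho+f$ lie in $\Delta$ for every root $\rho$ of $E_8$, and $E_0\subset N$ by \eqref{eq:transv}. Put $\Lambda'=\Pi\oplus N$, and call $x\in M$ \emph{good} if $\pair x{\Lambda'}=\Z_\ell$.

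\emph{Step 1: two good vectors of the same square which are congruent modulo $\Lambda'$ are $R$-conjugate.} We use only $t_u$ and $t'_u$ with $u\in N$. These preserve goodness and classes modulo $\Lambda'$.

Let $x=(a,b,x_0)$ be good. If neither $a$ nor $b$ is a unit, then $\pair{x_0}u$ is a unit for some $u\in N$, and applying $t_u$ makes $b$ a unit. Suppose that $b$ is a unit, and let $w$ be the $E_0$-component of $x_0$. For $u\in E_0$, the map $t'_u$ replaces $a$ by
\[
a-\pair wu-b\,q(u)=a+q(w)/b-b\,q(u+w/b),
\]
which equals $1$ for a suitable $u$. If instead $a$ is a unit, the symmetric argument first makes $b=1$. In all cases we may arrange that $a=1$.

So let $x=(1,b,x_0)$ and $y=(1,b',y_0)$, with $u=y_0-x_0\in N$. Then $t_ux=y+cf$ for some $c\in\Z_\ell$. Comparing squares gives $2c=0$, so $t_ux=y$.

\emph{Step 2: $\Lambda'=\Lambda$.} Let $\delta\in\Delta$ be good, and let $\delta_1$ be its component in $E^\perp$. Choose a primitive $w\in E_0$ such that $\delta'=w+\delta_1$ has square $-2$. The vectors $\delta'$ and $\delta'+f$ are good and congruent to $\delta$ modulo $E$, so they lie in $\Delta$ by Step 1. By \eqref{eq:transv} we get $\delta'\in N$, and hence $\delta\in\Lambda'$.

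If $\delta\in\Delta$ is not good, then $(r_\delta-1)\Lambda'\subset\ell\Lambda$. It follows that $\Lambda'+\ell\Lambda$ is stable under every $r_\delta$. It meets the orbit $\Delta$, so it contains $\Delta$. Nakayama's lemma gives $\Lambda'=\Lambda$, and both assertions follow.
\end{proof}

Let $V$ be the quotient of $\Lambda_{\Q_\ell}$ by its radical $V_0$. By Assumption~\ref{ass:lattice}(3), there is a unique linear map $M\to V$, $x\mapsto\bar x$, extending the projection on $\Lambda$ and such that $\pair x\lambda=\pair{\bar x}{\bar\lambda}$ for all $\lambda\in\Lambda$.

Let $G$ be the compact group of isometries of $M$ which preserve $\Lambda$ and act trivially on $M/\Lambda$. When $\dim V$ is odd, we call $g\in G$ \emph{general} if $\det(g|V)=1$ and the characteristic polynomial of $g|V$ has a simple root at $1$ and does not vanish at $-1$.

\begin{prop}\label{prop:fixed}
\leavevmode
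\begin{enumerate}
\item If $\dim V$ is even, some element of $R$ has neither $1$ nor $-1$ as an eigenvalue on $V$.
\item If $\dim V$ is odd, then for all $g_0\in G$ and $e_0\in M$ there is a general element $g\in Rg_0$ with a fixed point in $e_0+\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V'\subset V$ be a non-degenerate subspace of dimension at least $3$ containing $\Pi$. The maps $t_u$ and $t'_u$ with $\bar u\in V'$ are Zariski dense in the unipotent radicals of two opposite parabolic subgroups of $SO(V')$, and these radicals generate $SO(V')$. Together with $\iota$, they therefore generate a Zariski dense subgroup of $O(V')$. If $\dim V'$ is even, the elements of $SO(V')$ without eigenvalue $\pm1$ form a non-empty open set. Taking $V'=V$ proves (1).

For (2), choose $e\in e_0+E$ whose $E$-component is a primitive vector $w\in E_0$. By varying $q(w)$ we ensure that $\bar e$ is not isotropic. Lemma~\ref{lem:eichler} applies to $e$ and $g_0e$, and gives $g_1\in Rg_0$ with $g_1e=e$. The space $V'=\bar e^{\perp}$ has even dimension and contains $\Pi$, and the elements of $R$ listed above fix $e$. Multiplying $g_1$ by a suitable product of them, we obtain $g$ which fixes $e$ and acts on $V'$ with determinant $1$ and without eigenvalue $\pm1$.
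\end{proof}

\begin{lem}\label{lem:open}
Suppose that $\dim V$ is odd and that $M/\Lambda$ is free of rank $1$, generated by $e$. Let $g\in G$ be a general element which fixes $e$ and does not have the eigenvalue $1$ on $V_0$. Then every $h\in G$ close enough to $g$ is general and has a fixed point in $e+\Lambda$.
\end{lem}

\begin{proof}
For $h$ near $g$ we have $\det(h|V)=1$, so $1$ is an eigenvalue of $h|V$. By continuity $h$ is general and does not have the eigenvalue $1$ on $V_0$. Its characteristic polynomial on $M_{\Q_\ell}$ is thus $(T-1)^2Q_h(T)$, where $Q_h(1)\neq0$.

The $G$-module $M_{\Q_\ell}/V_0$ is the direct sum of $V$ and the kernel of $x\mapsto\bar x$, which is a line with trivial action. Hence $h$ is the identity on its generalized eigenspace for $1$, and $e_h=Q_h(h)e/Q_h(1)\in e+\Lambda_{\Q_\ell}$ is fixed by $h$. Moreover $e_h\to e$ as $h\to g$.

Choose a complement of the torsion submodule of $\Lambda$. For $h$ near $g$, the vector $e_h-e$ comes from an element $\lambda_h$ of this complement, and $\lambda_h\to0$. Then $(h-1)(e+\lambda_h)$ lies in the finite group $\Lambda_{\mathrm{tors}}$ and tends to $0$. So it vanishes for $h$ near $g$.
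\end{proof}

\section{Lefschetz thimbles and the choice of a surface}\label{sec:thimbles}

In this section $X$ is a smooth projective threefold over $k$, and $L$ is a line bundle on $X$. No conjecture is assumed.

\begin{ass}\label{ass:L}
The bundle $L$ is very ample, and there is a point $x_0\in X(\kb)$, with ideal $\mathfrak m$, such that $H^0(X_{\kb},L)\to L/\mathfrak m^5L$ is surjective and its kernel generates the $1$-jets of $L$ at every other point.
\end{ass}

Under this assumption, a dimension count shows that a general section with a prescribed $4$-jet at $x_0$ defines a surface which is smooth away from $x_0$.

Let $P=|L|$, let $\varphi\colon\mc S\to P$ be the universal surface, and let $\pi\colon\mc U\to P$ be its complement in $X\times P$. Let $D\subset P$ be the dual variety, which is geometrically irreducible, and put $B=P\setminus D$. The surfaces whose singular locus is one ordinary double point form a dense open subset $D^\circ\subset D$, since such surfaces exist by the previous paragraph. As $p\neq2$, the Morse lemma shows that $D^\circ$ is a smooth divisor. Near a node, $\varphi$ is \'etale locally the product of a non-degenerate quadratic form $\A^3\to\A^1$ with a smooth scheme. A general line in $P_{\kb}$ is therefore a Lefschetz pencil. We write $N(X,L)=\dim V(S)$ for a smooth member $S$ of $|L|$.

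\subsection{The extension attached to a cohomology class}
Fix $\alpha\in H^4(X,\Z_\ell(2))$. By Poincar\'e duality, it is a morphism $R\Gamma(X_{\kb},\Z_\ell(1))[2]\to\Z_\ell$ in $D^b_c(\Spec k,\Z_\ell)$. Let $\mc N\in D^b_c(P,\Z_\ell)$ be a cone of the composite
\[
R\pi_!\Z_\ell(1)[2]\longrightarrow R\Gamma(X_{\kb},\Z_\ell(1))[2]_P\overset{\alpha}{\longrightarrow}\Z_\ell .
\]
The octahedral axiom gives a morphism
\begin{equation}\label{eq:octa}
R\varphi_*\Z_\ell(1)[2]\longrightarrow\mc N
\end{equation}
whose cone is pulled back from $\Spec k$.

Let $\bar b$ be a geometric point of $B$, with fibers $S$ and $U$. Put
\[
\Lambda=H^3(U,\Z_\ell(2)),\qquad M=H^0(\mc N_{\bar b}^\vee),
\]
where $(-)^\vee=R\!\operatorname{Hom}(-,\Z_\ell)$. Since $U$ is affine, $H^4(U,\Z_\ell(2))=0$. We obtain an exact sequence of $\pi_1(B,\bar b)$-modules
\begin{equation}\label{eq:ext}
0\longrightarrow\Lambda\longrightarrow M\longrightarrow\Z_\ell\longrightarrow0 .
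\end{equation}
The dual of \eqref{eq:octa} gives an equivariant map $\partial\colon M\to H^2(S,\Z_\ell(1))$ extending the residue map on $\Lambda$. We give $M$ the form $\pair xy=\partial x\cdot\partial y$.

By the Gysin sequence, $\partial\Lambda_{\Q_\ell}=V(S)$, and this space is non-degenerate by \eqref{eq:orth}. Hence Assumption~\ref{ass:lattice}(3) holds, $V=V(S)$, and $V_0$ is a quotient of $H^3(X_{\kb},\Q_\ell(2))$. Fix $e_0\in M$ mapping to $1\in\Z_\ell$.

\begin{lem}\label{lem:support}
Let $b\in B$ be a closed point whose Frobenius has a fixed point in $e_0+\Lambda$. Then $\alpha_{k(b)}$ is in the image of the Gysin map
$H^2(S_b,\Z_\ell(1))\to H^4(X_{k(b)},\Z_\ell(2))$.
\end{lem}

\begin{proof}
The Hochschild--Serre spectral sequence gives $H^4(U_b,\Z_\ell(2))=H^1(k(b),\Lambda)$. By construction, the restriction of $\alpha$ to $U_b$ is, up to sign, the class of the extension \eqref{eq:ext} at $b$. This extension splits by hypothesis. Now apply the Gysin sequence over $k(b)$.
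\end{proof}

\subsection{Thimbles}
We use Picard--Lefschetz theory as in \cite[XV, XVIII]{SGA7}. Consider a strictly henselian trait over $P_{\kb}$ whose closed point $t$ maps to $D^\circ$ and whose geometric generic point $\bar\eta$ maps to $B$. The morphism \eqref{eq:octa} induces an isomorphism on vanishing cycles. So there is a triangle $\mc N_t\to\mc N_{\bar\eta}\to\Phi$, where $\Phi$ is free of rank $1$ and placed in degree $0$. Choosing a path from $\bar\eta$ to $\bar b$ in $B_{\kb}$ and dualizing, we get an exact sequence
\begin{equation}\label{eq:thimble}
\Phi^\vee\longrightarrow M\longrightarrow H^0(\mc N_t^\vee).
\end{equation}
The module $\Phi^\vee$ has a distinguished generator up to sign. We call its image $\delta\in M$ a \emph{thimble}. It lies in $\Lambda$, since $M\to\Z_\ell$ factors through $H^0(\mc N_t^\vee)$. The class $\partial\delta$ is the usual vanishing cycle, so $\pair\delta\delta=-2$. Let $\Delta$ be the set of all thimbles, and define $R$ as in Section~\ref{sec:groups}.

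\begin{lem}\label{lem:thimbles}
The image of $\pi_1(B_{\kb},\bar b)$ in $\operatorname{Aut}(M)$ is $R$. The set $\Delta$ is a single $R$-orbit, and it spans $\Lambda$.
\end{lem}

\begin{proof}
The inertia group of a trait acts trivially on the last term of \eqref{eq:thimble}. So $(\sigma-1)M\subset\Z_\ell\delta$ for each of its elements $\sigma$. If the trait is transverse to $D$, inertia acts on $H^2(S,\Z_\ell(1))$ through the reflection in $\partial\delta$. Since $\partial$ is injective on $\Z_\ell\delta$, its image in $\operatorname{Aut}(M)$ is $\{1,r_\delta\}$.

By the local product structure along $D^\circ$, the formation of $\pm\delta$ commutes with generization of $t$. Thus every thimble is conjugate under $\pi_1(B_{\kb})$, up to sign, to one attached to the generic point of $D$. Also $r_\delta\delta=-\delta$. By purity and the simple connectedness of $P_{\kb}$, the inertia groups over the generic point of $D$ generate $\pi_1(B_{\kb})$ topologically. This proves the first two assertions.

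A linear form $\Lambda\to\Z/\ell$ is an element $c\in H^3_c(U,\mu_\ell)$. Suppose that $c$ kills $\Delta$, and choose a Lefschetz pencil $T\subset P_{\kb}$ with base curve $Z$. Then $c$ is invariant under monodromy, and at each singular member it maps to zero in $\Phi/\ell$. It therefore extends to a section of $R^3\pi_!\mu_\ell$ on all of $T$.

The fibers of $\pi$ are smooth affine threefolds, so $R^i\pi_!\mu_\ell=0$ for $i<3$. Moreover $\mc U_T$ is an $\A^1$-bundle over $X_{\kb}\setminus Z$. Hence
\[
H^0(T,R^3\pi_!\mu_\ell)=H^3_c(\mc U_T,\mu_\ell)=H^1_c(X_{\kb}\setminus Z,\Z/\ell).
\]
The last group vanishes by weak Lefschetz. So $c=0$, and $\Delta$ spans $\Lambda$.
\end{proof}

\subsection{An $E_{10}$ configuration}
It remains to check Assumption~\ref{ass:lattice}(2). We use the following theorem of Ebeling \cite{Eb84}, \cite[Chapter~5]{Eb87}. Let $H$ be the Milnor lattice of an isolated complex surface singularity in $\C^3$ which is not simple, simple elliptic or a cusp. Then the vanishing cycles, which form one monodromy orbit, are exactly the vectors $v$ with $\pair vv=-2$ and $\pair vH=\Z$. Only a local model has to be lifted to characteristic zero, not $X$.

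\begin{lem}\label{lem:E10}
The set $\Delta$ contains ten vectors with the Gram matrix of the simple roots of $E_{10}$.
\end{lem}

\begin{proof}
We work over $\kb$. It suffices to find such vectors in $\partial\Delta$. We use twice that the vanishing cycle of a node, as a class in the compactly supported cohomology of the nearby fibers, commutes with generization on a strictly local base. Indeed, after extracting a square root of the critical value, an \'etale neighborhood of the node has a simultaneous resolution. The vanishing cycle is then, in each nearby smooth fiber, the generization of the class of the exceptional curve.

\emph{Step 1: a model.} Let
\[
w=w_4+w_2+w_1=\sum_{i=1}^3\,(u_i^4+a_iu_i^2+b_iu_i)\colon\A^3\longrightarrow\A^1,
\]
with $a_i,b_i\in\kb$ general. It has $27$ non-degenerate critical points. The critical values are distinct, because the derivative of a critical value with respect to $b_i$ is the $i$-th coordinate of the critical point.

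Lift the $a_i,b_i$ to $W(\kb)\subset\C$. Away from the critical values, adding the Fermat quartic curve at infinity compactifies $w$ to a smooth proper family. Thus $R^2w_!\Z_\ell(1)$ is lisse on the complement of $28$ disjoint sections of $\P^1_{W(\kb)}$. By \cite[XIII]{SGA1} it is tame, and it has the same geometric monodromy group in characteristics $0$ and $p$.

Over $\C$, the polynomial $w$ is a rescaled Morsification of the singularity $w_4$. This singularity has multiplicity $4$, so Ebeling's theorem applies to it. Modulo its radical, its Milnor lattice is the primitive lattice of a quartic surface. The latter is the sum of two copies of $E_{10}$ and $\langle-4\rangle$. So the Milnor lattice contains $E_{10}$, whose simple roots are vanishing cycles since $E_{10}$ is unimodular.

Let $H_w$ be the geometric generic stalk of $R^2w_!\Z_\ell(1)$ in characteristic $p$. We have shown that the Galois orbit of a vanishing cycle in $H_w$ contains ten vectors with the required Gram matrix.

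\emph{Step 2: placing the model in $X$.} Choose local coordinates $u_1,u_2,u_3$ at $x_0$ and a section $\tau$ of $L$ with $\tau(x_0)\neq0$. For $j=1,2,4$, choose sections $F_j$ with $F_j/\tau\equiv w_j\bmod\mathfrak m^5$, such that $\{F_4=0\}$ is smooth away from $x_0$. Consider the surfaces
\[
S_{s,t}=\{F_4+s^2F_2+s^3F_1-s^4t\,\tau=0\}\subset X .
\]
Blow up $(x_0,0)$ in $X\times\A^1_s$. The fiber over $s=0$ becomes $\widetilde X\cup\P^3$, where $\widetilde X$ is the blow-up of $X$ at $x_0$. The strict transform of our family meets $\P^3$ in the closure of $\{w=t\}$. It meets $\widetilde X$ in a smooth surface, and $\widetilde X\cap\P^3$ in the Fermat quartic.

It is therefore transverse to all strata of the fiber, except at one node when $t$ is a critical value of $w$. Consequently, near the line $s=0$ and for $s\neq0$, the surface $S_{s,t}$ is smooth except along $27$ branches $t=c(s)$, where it has exactly one node.

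Remove $\widetilde X$. We obtain a flat family $\psi\colon\mc Y\to\A^2_{s,t}$ with fibers $S_{s,t}$ for $s\neq0$ and $\{w=t\}\subset\A^3$ for $s=0$. Generization in $R^2\psi_!\Z_\ell(1)$, from the generic point of $\{s=0\}$ to that of $\A^2$, gives a map
\[
H_w\longrightarrow H^2(S,\Z_\ell(1)).
\]
It preserves the intersection forms, and it sends a vanishing cycle of $w$ to an element of $\partial\Delta$. It is equivariant for the decomposition group, which surjects onto the Galois group of $\kb(t)$ and preserves $\partial\Delta$. So it maps the whole orbit of Step 1 into $\partial\Delta$.
\end{proof}

\subsection{The choice of a surface}

\begin{thm}\label{thm:surface}
Let $(X,L)$ satisfy Assumption~\ref{ass:L}, and let $B'\subset B$ be a dense open subset.
\begin{enumerate}
\item If $N(X,L)$ is even, there is a closed point $b\in B'$ whose Frobenius has neither $1$ nor $-1$ as an eigenvalue on $V(S_b)$.
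\item If $N(X,L)$ is odd, then for every $\alpha\in H^4(X,\Z_\ell(2))$ there is a closed point $b\in B'$ of degree prime to $\ell$, with Frobenius $F$, such that $\alpha_{k(b)}$ comes from $H^2(S_b,\Z_\ell(1))$ and
\[
\Ker\bigl(F-F^{-1}\mid V(S_b)\bigr)=V(S_b)^F
\]
is a line.
\end{enumerate}
\end{thm}

\begin{proof}
Assumption~\ref{ass:lattice} holds by Lemmas~\ref{lem:thimbles} and~\ref{lem:E10}. By Chebotarev's theorem \cite[Theorem~7]{Ser}, the Frobenius elements of the closed points of $B'$ are dense in $\pi_1(B,\bar b)$. So (1) follows from Proposition~\ref{prop:fixed}(1), applied with $\alpha=0$.

For (2), the elements of $\pi_1(B,\bar b)$ lying over the Frobenius of $k$ act on $M$ through a full coset $Rg_0$. By Proposition~\ref{prop:fixed}(2), one of them, say $g$, is general and fixes a point of $e_0+\Lambda$. It does not have the eigenvalue $1$ on $V_0$, because $H^3(X_{\kb},\Q_\ell(2))$ has weight $-1$.

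By Lemma~\ref{lem:open}, all elements of a neighborhood of $g$ are general and have a fixed point in $e_0+\Lambda$. After shrinking the neighborhood, their degrees in $\widehat\Z$ are congruent to $1$ modulo $\ell$. Choose a Frobenius element in it and apply Lemma~\ref{lem:support}.
\end{proof}

\section{Algebraicity of determinants}\label{sec:det}

Let $S$ be a smooth projective surface over an algebraically closed field, and let $V\subset H^2(S,\Q_\ell(1))$ be a subspace of dimension $N$. We regard $\det V=\bigwedge^NV$ as a line in $V^{\otimes N}\subset H^{2N}(S^N,\Q_\ell(N))$.

\subsection{Pfaffians of Frobenius}

\begin{lem}\label{lem:pfaffian}
Let $S$ be a smooth projective surface over a finite field, with Frobenius $F$. Let $V\subset H^2(\overline S,\Q_\ell(1))$ be a non-degenerate $F$-stable subspace whose orthogonal projector is algebraic, and let $I=\Ker(F-F^{-1}\mid V)$.
\begin{enumerate}
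\item If $I=0$, then $\det V$ is algebraic.
\item If $I$ is a line and $\det V$ is algebraic, then $I$ is algebraic.
\end{enumerate}
\end{lem}

\begin{proof}
Up to powers of $p$, the isometries $F^{\pm1}$ are induced by the graph of the Frobenius endomorphism and its transpose. Hence the skew-adjoint endomorphism $F-F^{-1}$ of $V$ corresponds to an algebraic class $\omega\in\bigwedge^2V$. Its rank is $\dim V-\dim I=2m$, and $\omega^m$ spans $\bigwedge^{2m}I^\perp$.

Exterior products, permutations of the factors and contractions by the intersection form all preserve algebraic classes on the powers of $S$. So $\omega^m$ is algebraic, which proves (1). In case (2), the contraction of a generator of $\det V$ with $\omega^m$ is algebraic. It is a non-zero vector orthogonal to $I^\perp$, so it spans $I$.
\end{proof}

\subsection{Deformation}
That the Lefschetz standard conjecture controls the deformation of algebraic classes goes back to Abdulali \cite{Abd} and Andr\'e \cite{An96}; see \cite{An06} for positive characteristic. We include a proof which uses neither positivity nor the semisimplicity of motives.

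\begin{lem}\label{lem:deform}
Assume the Lefschetz standard conjecture over $\kb$. Let $h\colon\mc Y\to T^\circ$ be a smooth projective morphism with connected fibers onto a smooth connected affine curve over $\kb$. Let $\sigma$ be a section of $R^{2m}h_*\Q_\ell(m)$. If $\sigma_s$ is algebraic for one closed point $s$, then $\sigma$ is algebraic on the geometric generic fiber.
\end{lem}

\begin{proof}
We omit Tate twists. Let $T$ be the smooth compactification of $T^\circ$. By \cite{dJ} there are a smooth projective variety $Y$ and a morphism $f\colon Y\to T$ such that $Y^\circ=f^{-1}(T^\circ)$ has a proper, surjective and generically finite $T^\circ$-morphism $g\colon Y^\circ\to\mc Y$.

By \cite[6.2.5]{BBD} we may choose an isomorphism $Rf_*\Q_\ell[\dim Y]\simeq\bigoplus_j\mc P_j[-j]$, with $\mc P_j$ perverse and semisimple. Then
\[
H^*(Y)=\bigoplus_{a,j}H^{a,j},\qquad H^{a,j}=H^a(T,\mc P_j),\qquad a\in\{-1,0,1\}.
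\]
The class $\phi$ of a fiber acts with bidegree $(2,0)$. An ample class $\eta$ acts as $\sum_{i\geq0}\eta_i$, where $\eta_i$ has bidegree $(i,2-i)$. By the absolute and relative hard Lefschetz theorems \cite[6.2.10]{BBD}, $\phi$ maps $H^{-1,j}$ isomorphically onto $H^{1,j}$, and $\phi$ and $\eta_0$ belong to commuting $\mathfrak{sl}_2$-triples. Thus $\phi+\eta_0$ has the hard Lefschetz property, and $(\phi+\eta_0)^\vee=\phi^\vee+\eta_0^\vee$.

We claim that there is an algebraic operator $\psi$ of degree $-2$ with $\phi\psi\phi=\phi$. Let $\rho(u)$ act on $H^{a,j}$ by $u^a$. Then
\[
\rho(u)\,(\eta+u^{-2}\phi)\,\rho(u)^{-1}=\phi+\eta_0+u\eta_1+u^2\eta_2 .
\]
Therefore $\Psi(u)=(\eta+u^{-2}\phi)^\vee$ is a rational function of $u$, and its component lowering $a$ by $2$ is $u^2\phi^\vee+O(u^3)$. For $u=1/n$ with $n\geq1$ an integer, the class $\eta+u^{-2}\phi$ is ample, so $\Psi(u)$ is algebraic. It follows that all Laurent coefficients of $\Psi$ at $0$ are algebraic. Let $\psi$ be the coefficient of $u^2$. Only its component lowering $a$ by $2$ contributes to $\phi\psi\phi$, so $\phi\psi\phi=\phi\phi^\vee\phi=\phi$.

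Since $T^\circ$ is affine, $\sigma$ lifts to $\widetilde\sigma\in H^{2m}(\mc Y)$. Write $g^*\widetilde\sigma=\xi+\xi_0$, with
\[
\xi\in\bigoplus_jH^{-1}(T^\circ,\mc P_j)=\bigoplus_jH^{-1,j},\qquad \xi_0\in\bigoplus_jH^0(T^\circ,\mc P_j).
\]
The class $[s]\in H^2_c(T^\circ)$ kills $\xi_0$, because $H^2_c(T^\circ,\mc P_j)=0$. Hence $\phi\xi$ is the image in $H^*(Y)$ of $g^*([s]\cup\widetilde\sigma)\in H^*_c(Y^\circ)$. This is the pull-back under $g$ of the class of a cycle supported on $\mc Y_s$, so $\phi\xi$ is algebraic.

Thus $\xi'=\psi\phi\xi$ is algebraic and $\phi\xi'=\phi\xi$. In other words, $\xi'$ and $g^*\widetilde\sigma$ have the same component with $a=-1$, and so they agree on the geometric generic fiber. The algebraic class $g_*(\xi'|_{Y^\circ})$ therefore restricts to $\deg(g)\sigma$ there.
\end{proof}

\subsection{Acquiring a node}
Let $X$ be a smooth projective threefold over $k$, and let $L$ be very ample. Let $X'$ be the blow-up of a point $x\in X(k)$, with exceptional divisor $E$, and suppose that $L'=L(-2E)$ is very ample. Let $S'\in|L'|(\kb)$ be smooth and transverse to $E$. Its image $S_0\in|L|$ has one node, at $x$. Let $S_1\in|L|(\kb)$ be smooth with $x\notin S_1$, and let $S$ be the geometric generic member of the pencil spanned by $S_0$ and $S_1$.

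\begin{lem}\label{lem:node}
We have $N(X',L')=N(X,L)-1$. If $\det V(S)$ and the projector onto $V(S')$ are algebraic, then so is $\det V(S')$.
\end{lem}

\begin{proof}
Restrict the pencil to the strict henselization at $S_0$, and extract a square root of the parameter. Call the resulting family $\mc T$. Its total space has an ordinary double point at $x$; let $\mc T'$ be the blow-up of this point. The special fiber $\mc T'_0$ is the union of $S'$ and a smooth quadric, glued along a conic.

The bundles $\mc O_{S'}$ and $\mc O(1,-1)$ are both trivial on the conic, so they glue to a line bundle $\mc M$ on $\mc T'_0$. Let $\delta\in H^2(S,\Q_\ell(1))$ be the generization of $c_1(\mc M)$. It has square $-2$ and is orthogonal to $H^2(S_0,\Q_\ell(1))$.

The latter space embeds isometrically as a hyperplane in $H^2(S,\Q_\ell(1))$. It also embeds in $H^2(S',\Q_\ell(1))$, as the orthogonal complement of the conic. So it contains $V(S')$, and \eqref{eq:orth} gives
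\[
V(S)=\Q_\ell\delta\oplus V(S').
\]
This proves the first assertion.

Put $N=N(X,L)$, and let $Z$ be a cycle with $\Q_\ell$-coefficients on $S^N$ whose class spans $\det V(S)$. After a finite base change, specialize it to a cycle $Z_0$ on $\mc T'_0\times S_0^{N-1}$. Let $Z_1$ be the push-forward of $c_1(\mc M)\cap Z_0$ to $S_0^{N-1}$, and choose a cycle $Z_2$ on $(S')^{N-1}$ which pushes forward to $Z_1$. For $v_2,\dots,v_N\in V(S')$ we have
\[
\int_{Z_2}v_2\otimes\dots\otimes v_N
=\int_{Z_0}c_1(\mc M)\otimes v_2\otimes\dots\otimes v_N
=\int_Z\delta\otimes v_2\otimes\dots\otimes v_N .
\]
The right-hand side is a non-zero alternating form in $v_2,\dots,v_N$. Hence the projection of $[Z_2]$ to $V(S')^{\otimes(N-1)}$ spans $\det V(S')$.
\end{proof}

\begin{prop}\label{prop:det}
Assume the Lefschetz standard conjecture over $\kb$. Suppose that $(X,L)$ satisfies Assumption~\ref{ass:L} and that $N(X,L)$ is even. Then $\det V(S')$ is algebraic for every smooth $S'\in|L'|(\kb)$ transverse to $E$.
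\end{prop}

\begin{proof}
All the projectors in \eqref{eq:orth} are algebraic by hypothesis. By Theorem~\ref{thm:surface}(1) and Lemma~\ref{lem:pfaffian}(1), we can choose $S_1$, not passing through $x$, such that $\det V(S_1)$ is algebraic.

Over the smooth locus of the pencil spanned by $S_0$ and $S_1$, the lines $\det V$ form a local system of order at most $2$. It has a non-zero section on a connected \'etale cover $T^\circ$. Lemma~\ref{lem:deform}, applied to the $N(X,L)$-th fiber power of the family over $T^\circ$, shows that $\det V(S)$ is algebraic. We conclude by Lemma~\ref{lem:node}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $d=1$ is trivial. For a surface $S$, the cokernel of
\begin{equation}\label{eq:kummer}
\Pic(S)_{\Z_\ell}\longrightarrow H^2(S,\Z_\ell(1))
\end{equation}
is the Tate module of $\Br(S)$, which is torsion-free. So let $d\geq3$.

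We must show that a class $\alpha\in H^{2d-2}(X,\Z_\ell(d-1))$ is in the image of \eqref{eq:cl} as soon as its image $\bar\alpha\in H^{2d-2}(X_{\kb},\Q_\ell(d-1))$ is algebraic. By taking norms, we may replace $k$ by any extension of degree prime to $\ell$. In particular, we may assume that any given non-empty variety has rational points.

\emph{Step 1: reduction to $d=3$.} Let $\eta$ be a hyperplane class. The inverse Lefschetz isomorphism is algebraic, so $\bar\alpha=\eta^{d-2}\lambda$ for an algebraic class $\lambda\in H^2(X_{\kb},\Q_\ell(1))$.

Suppose that $d\geq4$, and let $Y\subset X$ be a smooth hyperplane section. The affine variety $X\setminus Y$ has cohomological dimension at most $d+1<2d-2$. So $\alpha$ is the push-forward of a class $\beta\in H^{2d-4}(Y,\Z_\ell(d-2))$. By weak Lefschetz, $\bar\beta=\eta^{d-3}\lambda|_Y$, which is algebraic. By induction we may assume that $d=3$.

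\emph{Step 2: parity.} Let $A$ be very ample on $X$, let $L=A^{\otimes r}$ with $r\geq11$, and let $x_1,x_2\in X(k)$ be distinct. For $j=1,2$, let $X_j$ be the blow-up of $x_1,\dots,x_j$, and put $L_j=L(-2E_1-\dots-2E_j)$.

The bundle $A^{\otimes3}(-E_1-\dots-E_j)$ is very ample. Thus $L$, $L_1$ and $L_2$ are each the product of a very ample bundle with the pull-back of $A^{\otimes5}$, and they satisfy Assumption~\ref{ass:L}.

Take $(X',L')=(X_1,L_1)$ if $N(X,L)$ is even, and $(X',L')=(X_2,L_2)$ otherwise. By Lemma~\ref{lem:node}, $N(X',L')$ is odd. By Proposition~\ref{prop:det}, $\det V(S_b)$ is algebraic for all closed points $b$ of a dense open subset $B'\subset|L'|$. It suffices to treat the pull-back of $\alpha$ to $X'$, which we again call $\alpha$.

\emph{Step 3: construction of the cycle.} Choose $b\in B'$ as in Theorem~\ref{thm:surface}(2), and replace $k$ by $k(b)$. Write $i\colon S=S_b\hookrightarrow X'$, so that $\alpha=i_*\xi$ with $\xi\in H^2(S,\Z_\ell(1))$. By \eqref{eq:orth},
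\[
\bar\xi=i^*\bigl([S]^{-1}\bar\alpha\bigr)+v,\qquad v\in V(S)^F .
\]
The first term is algebraic because $[S]^{-1}$ is. The second is algebraic by Lemma~\ref{lem:pfaffian}(2).

So $\bar\xi$ is algebraic and Galois invariant, and it comes from $\Pic(S)_{\Q_\ell}$. By weights, $H^2(S,\Q_\ell(1))$ injects into $H^2(S_{\kb},\Q_\ell(1))$. Hence $\xi$ is torsion in the cokernel of \eqref{eq:kummer}, and so $\xi\in\Pic(S)_{\Z_\ell}$. Thus $\alpha=i_*\xi$ is the class of a $1$-cycle with $\Z_\ell$-coefficients.

\emph{Step 4: the consequences.} The group $H^1(k,H^{2d-3}(X_{\kb},\Z_\ell(d-1)))$ is the kernel of restriction to $\kb$ in the target of \eqref{eq:cl}, and it is finite by weights. On homologically trivial cycles, \eqref{eq:cl} is the Abel--Jacobi map \cite[Remark~2.1(1)]{SS}. This gives (i).

The map \eqref{eq:cl} is surjective if and only if it is so after tensoring with $\Q_\ell$. Since $\eta^{d-2}$ and its inverse are algebraic, this is equivalent to the Tate conjecture for divisors on $X$. This gives (ii).

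Finally, by \cite[Th\'eor\`eme~2.2]{CTK}, the torsion in the cokernel of the codimension $2$ cycle map is the quotient of $H^3_{\mathrm{nr}}(k(X)/k,\Q_\ell/\Z_\ell(2))$ by its maximal divisible subgroup. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
The preceding proof uses the standard conjecture for two purposes only. The first is the algebraicity of the inverse Lefschetz isomorphisms of $X$, of its linear sections and of their blow-ups. The second is the algebraicity of $\det V(S_b)$.

Choose $\eta$ and $A$ from a projective embedding of the lifting of $X$. Smooth hyperplane sections and rational points lift, so every variety in Steps 1 and 2 lifts. For $r$ large we have $H^1(X',L')=0$, and then $S_b$ lifts together with its embedding in $X'$.

Embed $W(\kb)$ in $\C$. The inverse Lefschetz isomorphisms of the complex fibers are Hodge classes. So is the determinant of the vanishing cohomology of the lifted surface, since it is a rational Hodge structure of rank $1$. They are algebraic by hypothesis, and they remain so after specialization to $\kb$.
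\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kollar}]
A smooth complete intersection $X$ of dimension $d\geq3$ lifts to $W(k)$. By weak Lefschetz, $H^2(X_{\kb},\Z_\ell(1))$ is generated by the hyperplane class. By duality, the degree identifies $H^{2d-2}(X_{\kb},\Z_\ell(d-1))$ with the trivial Galois module $\Z_\ell$, and the target of \eqref{eq:cl} surjects onto it. By Theorem~\ref{thm:hodge}, the map \eqref{eq:cl} is surjective. So $X$ carries a $1$-cycle of degree prime to $\ell$, for every $\ell\neq p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CT}]
The finiteness of $\Br(X)\{\ell\}$ is equivalent to the Tate conjecture for divisors on $X$. Under this condition \eqref{eq:cl} is surjective, by Theorem~\ref{thm:main} or Theorem~\ref{thm:hodge}. By the argument of Saito \cite{Sai}, this implies Conjecture~\ref{conj:CT}; see \cite[Proposition~3.2]{CT}. This proves (i).

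In case (ii), the geometric generic fiber has $H^1(-,\mu_{\ell^m})=0$, and its $H^2(-,\mu_{\ell^m})$ is generated by the hyperplane class. Apply the Leray spectral sequence over an affine open subset of $C_{\kb}$ over which $X$ is smooth. It shows that $H^2(X_{\kb},\Q_\ell(1))$ is spanned by the hyperplane class and vertical divisors. So (i) applies.

The Hochschild--Serre spectral sequence shows likewise that $\Br(K)\{\ell\}$ surjects onto $\Br(X_K)\{\ell\}$. By global reciprocity, a family of local zero-cycles of degree $1$ therefore satisfies the hypothesis of Conjecture~\ref{conj:CT}. We obtain a global zero-cycle of degree congruent to $1$ modulo $\ell$, for every $\ell\neq p$.
\end{proof}

\begin{thebibliography}{SGA7}

\bibitem[Abd]{Abd} S. Abdulali, \emph{Algebraic cycles in families of abelian varieties}, Canad. J. Math. \textbf{46} (1994), 1121--1134.

\bibitem[An96]{An96} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996), 5--49.

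\bibitem[An06]{An06} Y. Andr\'e, \emph{D\'eformation et sp\'ecialisation de cycles motiv\'es}, J. Inst. Math. Jussieu \textbf{5} (2006), 563--603.

\bibitem[Bea]{Bea} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in: Lecture Notes in Math. \textbf{1194}, Springer, 1986, 8--18.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, in: Proc. Sympos. Pure Math. \textbf{67}, Amer. Math. Soc., 1999, 1--12.

\bibitem[CTK]{CTK} J.-L. Colliot-Th\'el\`ene and B. Kahn, \emph{Cycles de codimension $2$ et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis}, J. K-Theory \textbf{11} (2013), 1--53.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

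\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[Eb84]{Eb84} W. Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. \textbf{77} (1984), 85--99.

\bibitem[Eb87]{Eb87} W. Ebeling, \emph{The monodromy groups of isolated singularities of complete intersections}, Lecture Notes in Math. \textbf{1293}, Springer, 1987.

\bibitem[GHS]{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra \textbf{322} (2009), 463--478.

\bibitem[Kle]{Kle} S. Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 359--386.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Trento examples}, in: Classification of irregular varieties, Lecture Notes in Math. \textbf{1515}, Springer, 1992.

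\bibitem[Sai]{Sai} S. Saito, \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. \textbf{98} (1989), 371--404.

\bibitem[SS]{SS} F. Scavia and F. Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.

\bibitem[Sch98]{Sch98} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. \textbf{311} (1998), 493--500.

\bibitem[Sch99]{Sch99} C. Schoen, \emph{On the image of the $l$-adic Abel--Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. \textbf{12} (1999), 795--838.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Zeta and $L$ functions}, in: Arithmetical algebraic geometry, Harper and Row, 1965, 82--92.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

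\bibitem[SGA7]{SGA7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique. II}, Lecture Notes in Math. \textbf{340}, Springer, 1973.

\bibitem[TX]{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Tot]{Tot} B. Totaro, \emph{On the integral Hodge and Tate conjectures over a number field}, Forum Math. Sigma \textbf{1} (2013), e4.

\bibitem[Voi]{Voi} C. Voisin, \emph{The Hodge conjecture}, in: Open problems in mathematics, Springer, 2016, 521--543.

\end{thebibliography}

\end{document}
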